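# Vector fields on Fano manifolds: the conjectures of Hwang–Mok and Fu–Hwang

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hwang and Mok conjectured that on an $n$-dimensional Fano manifold $X$ of Picard number one, no nonzero vector field vanishes to order three at a general point, and $\dim\operatorname{Aut}(X)\le n^2+2n$. We prove both statements whenever the minimal rational tangents span the tangent space, with no smoothness or irreducibility hypothesis. We show that both are false without the spanning hypothesis. We also prove the Fu–Hwang conjecture that smooth equivariant compactifications of vector groups with Picard number one are Euler-symmetric.

## 1. Introduction

Let $X$ be a connected complex projective manifold of dimension $n$. Put $\mathfrak g=H^0(X,T_X)$. For a subalgebra $\mathfrak h\subset\mathfrak g$, let $\mathfrak h_x^k$ be the space of its elements vanishing to order at least $k$ at $x$.

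For Fano manifolds of Picard number one, Hwang and Mok [HM] made two conjectures.

* **(HM1)** $\mathfrak g_x^3=0$ at a general point $x$.
* **(HM2)** $\dim\mathfrak g\le n^2+2n$, with equality only for $\mathbb P^n$.

### Previous results

Hwang [H] proved that the vanishing order at a general point is at most $n$. The other known results involve the *variety of minimal rational tangents* (VMRT) $\mathcal C_x\subset\mathbb P(T_xX)$, recalled in §2.

Hwang and Mok [HM] proved (HM1) when $\mathcal C_x$ is smooth, irreducible and linearly nondegenerate. They proved (HM2) when it is also linearly normal. Building on the classification begun in [FH1], Fu, Ou and Xie [FOX] removed linear normality and determined the cases with $\dim\mathfrak g\ge n(n+1)/2$. They still assume that $\mathcal C_x$ is smooth, irreducible and nondegenerate.

### New results

Our first theorem removes smoothness and irreducibility. It also allows any Picard number and several families of curves.

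**Theorem 1.** *Suppose that the VMRTs of finitely many minimal rational components of $X$ together span $T_xX$ for general $x$. Then, for general $x$:*

1. *$\mathfrak g_x^3=0$ and $\dim\mathfrak g_x^2\le n$;*
2. *$\dim\mathfrak g\le n^2+2n$, with equality if and only if $X\cong\mathbb P^n$;*
3. *if $X$ is Fano, every automorphism of $X$ is determined by its $2$-jet at $x$.*

The remaining hypothesis cannot be dropped.

**Theorem 2.** *For $m\ge3$, let $X_m$ be Pasquier's horospherical variety of type $(B_m,\omega_{m-1},\omega_m)$. It is a Fano manifold of Picard number one and dimension $n=m(m+3)/2$. At a general point,*
$$\dim\mathfrak g_x^k\ \ge\ 2\sum_{j\ge 2k-1}\binom{m-1}{j}\qquad(k\ge1),$$
*and $\dim\mathfrak g\ge2^m$. Hence (HM1) fails for all $m\ge6$, and (HM2) fails for all $m\ge14$.*

Thus no constant bounds the vanishing order, and no polynomial in $n$ bounds $\dim\mathfrak g$. The varieties $X_m$ and their automorphism groups are due to Pasquier [P]. The failure of (HM2) follows from his computation by counting dimensions, but seems to have gone unnoticed: it is still stated as a conjecture in [FOX].

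An *additive action* on $X$ is an algebraic action of $\mathbb G_a^n$ with an open orbit. An embedded variety is *Euler-symmetric* if a general point is an isolated fixed point of a $\mathbb C^*$-action by projective automorphisms which acts by scalars on the tangent space.

**Theorem 3.** *Let $X$ be a Fano manifold of Picard number one with an additive action. Then $X$ is Euler-symmetric in a suitable projective embedding. If $X\not\cong\mathbb P^n$, the subgroups of $\operatorname{Aut}(X)$ defined by any two additive actions are conjugate.*

The first assertion is Conjecture 5.1 of Fu and Hwang [FH3]. Both assertions were known when the VMRT is smooth [FH2, FH3]. Projective space is a true exception to uniqueness [HT].

### The method

The starting point is an idea of Adams [A, proof of Theorem 8.1]: if a connected group acts locally freely on frames of one order, its stabilizers at the next order are central. We use a relative, infinitesimal form of it:
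$$\text{if }\ [\mathfrak h,\mathfrak h]^2_x=0,\quad\text{then}\quad[\mathfrak h^2_x,\mathfrak h^1_x]=0. \tag{1}$$
This holds because $[\mathfrak g^i_x,\mathfrak g^j_x]\subset\mathfrak g_x^{i+j-1}$.

We apply (1) to a smallest solvable algebra that does not act locally freely on general first-order frames. The resulting commutation relations force two degenerations of minimal rational curves to have the same limit. This contradicts the smoothness of the space of curves through $x$, which holds even when the VMRT is singular.

## 2. Minimal rational curves

A *minimal rational component* is an irreducible component of $\operatorname{RatCurves}^n(X)$ whose members through a general point form a nonempty proper family. Every Fano manifold has one, and $\operatorname{Aut}^0(X)$ preserves each of them. Fix finitely many such components and call their members *minimal curves*.

Let $H_x$ be the space of maps $f:\mathbb P^1\to X$ that are birational onto a minimal curve and satisfy $f(0)=x$. Put $K_x=H_x/\operatorname{Aut}(\mathbb P^1,0)$. We use the following known facts, for $x$ in a dense Zariski open set.

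* **(R1)** Every $f\in H_x$ is free. The space $H_x$ is smooth, and its tangent space at $f$ consists of the sections of $f^*T_X$ vanishing at $0$. It is a principal bundle over $K_x$, which is smooth and projective, possibly disconnected [Ko, II.1–II.3].
* **(R2)** Every $f\in H_x$ has $f'(0)\ne0$, and $\tau:K_x\to\mathbb P(T_xX)$, $[f]\mapsto[f'(0)]$, is a finite morphism [Ke, Theorems 3.3 and 3.4]. Its image is the VMRT $\mathcal C_x$.
* **(R3)** The *standard* maps, those with $f^*T_X\cong\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{n-1-p}$, form a dense open subset of $H_x$. Here $p=\dim_{[f]}K_x$ [Ko, IV.2.9].
* **(R4)** A general minimal curve avoids any given closed subset of codimension at least two [Ko, II.3.7]. It meets any given reduced divisor transversally. The latter follows from generic smoothness, since the evaluation map is smooth along free curves.
* **(R5)** If $\mathcal C_x=\mathbb P(T_xX)$ for general $x$, then $X\cong\mathbb P^n$ [CMS].

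## 3. Solvable algebras act locally freely on general frames

**Proposition 4.** *Suppose that $\mathcal C_x$ spans $\mathbb P(T_xX)$ for general $x$. If $\mathfrak h\subset\mathfrak g$ is solvable, then $\mathfrak h_x^2=0$ for general $x$.*

*Proof.* Take a counterexample $\mathfrak h$ of least dimension. It has an ideal $\mathfrak h'$ of codimension one containing $[\mathfrak h,\mathfrak h]$. By minimality, $(\mathfrak h')^2_y=0$ for general $y$. So $\mathfrak h_y^2$ is a line.

Choose a small coordinate ball $U$ of general points and a holomorphic family $(v_y)_{y\in U}$ of generators of these lines. We may assume that
$$\Psi:U\to\mathbb P(\mathfrak h),\qquad y\mapsto[v_y],$$
has constant rank. By (1),
$$[v_y,w]=0\qquad\text{whenever }w\in\mathfrak h\text{ and }w(y)=0. \tag{2}$$
In coordinates, write
$$v_y(z)=\tfrac12B_y(z-y,z-y)+O(|z-y|^3),$$
where $B_y:\operatorname{Sym}^2\mathbb C^n\to\mathbb C^n$ is nonzero. Put $\ker B_y=\{\xi:B_y(\xi,\cdot)=0\}$. We regard vector fields as derivations, so $v^k$ denotes a $k$-fold composition.

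**Step 1. The image of $B_y$ lies in $\ker B_y$. For every holomorphic germ $\varphi$ at $y$, the function $v_y^k\varphi$ vanishes to order at least $2k$ at $y$.**

Differentiating in the parameter $y$, put $u_\xi=-\partial_\xi v_y\in\mathfrak h$. Then
$$u_\xi(z)=B_y(\xi,z-y)+O(|z-y|^2).$$
By (2), $[v_y,u_\xi]=0$. Writing $B=B_y$, the quadratic term of this identity is
$$B(\xi,B(\eta,\eta))=2B(\eta,B(\xi,\eta)).$$
Taking $\xi=\eta$ gives $B(\eta,B(\eta,\eta))=0$. Differentiating this in the direction $\xi$ gives
$$B(\xi,B(\eta,\eta))=-2B(\eta,B(\xi,\eta)).$$
Hence $B(\xi,B(\eta,\eta))=0$, which is the first assertion.

Next, $d\Psi_y(\xi)=0$ if and only if $u_\xi\in\mathbb Cv_y=\mathfrak h^2_y$, that is, if and only if $\xi\in\ker B_y$. So the fibre $L$ of $\Psi$ through $y$ is a submanifold with $T_zL=\ker B_z$. Let $I$ be its ideal sheaf.

For every $z\in L$, the field $v_y$ is a multiple of $v_z$. It therefore vanishes to order two at $z$, and its quadratic term there takes values in $T_zL$. Consequently $v_y(\mathcal O)\subset I^2$ and $v_y(I)\subset I^3$. The Leibniz rule gives $v_y(I^r)\subset I^{r+2}$, so $v_y^k\varphi\in I^{2k}$.

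**Step 2. The field $v_y$ vanishes on every minimal curve through $y$.**

By (R3), it suffices to treat a standard $f\in H_y$. For small $t$, the section $f^*v_{f(t)}$ has a double zero at $t$. It therefore lies in the summand $\mathcal O(2)=T_{\mathbb P^1}$, and equals $a(t)(s-t)^2\partial_s$ with $a$ holomorphic.

If $a(0)\neq0$, these fields span $H^0(T_{\mathbb P^1})=\mathfrak{sl}_2$. Then the subalgebra of $\mathfrak h$ tangent to the curve surjects onto $\mathfrak{sl}_2$, contradicting solvability. Hence $f^*v_y=0$.

**Step 3. Two degenerations have the same limit.**

Fix $x\in U$, centre the coordinates at $x$, and write $v=v_x$ and $B=B_x$. Since $B\ne0$ and $\mathcal C_x$ spans, there are $f,\tilde f\in H_x$ with
$$\alpha=f'(0),\qquad\beta=\tilde f'(0),\qquad\gamma:=B(\alpha,\beta)\neq0.$$
The fields $u_\alpha,u_\beta$, formed at $y=x$, vanish at $x$. For $\lambda\in\mathbb C^*$, their flows give elements of $H_x$:
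$$f_\lambda(t)=\exp(\lambda u_\beta)\,f(t/\lambda),\qquad \tilde f_\lambda(t)=\exp(\lambda u_\alpha)\,\tilde f(t/\lambda).$$
Since $\gamma\in\ker B$,
$$f_\lambda'(0)=\gamma+\alpha/\lambda,\qquad\tilde f_\lambda'(0)=\gamma+\beta/\lambda. \tag{3}$$

After composition with $\tau$, the maps $\varepsilon\mapsto[f_{1/\varepsilon}]$ and $\varepsilon\mapsto[\tilde f_{1/\varepsilon}]$ extend over $\varepsilon=0$. Because $\tau$ is finite, Riemann's extension theorem shows that they extend holomorphically as maps to $K_x$. Call their values at $0$ respectively $R$ and $\tilde R$. We claim that $R=\tilde R$.

Fix a holomorphic germ $\varphi$ at $x$. By Step 1, the function $(y,z)\mapsto(v_y^k\varphi)(z)$ vanishes to order at least $2k$ along the diagonal. Its Taylor expansion at $(x,x)$ therefore has the form
$$(v_y^k\varphi)(z)=Q_k(z-y)+(\text{terms of degree}>2k), \tag{4}$$
with $Q_k$ homogeneous of degree $2k$. Let $c_k(\varphi)$ be the coefficient of $s^kt^k$ in $Q_k(t\alpha+s\beta)$. This number is unchanged when $\alpha$ and $\beta$ are interchanged.

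Write $v_{\tilde f(-s)}=v+s\,b(s)$, so that $b(0)=u_\beta$. By Step 2, $v_{\tilde f(-s)}$ vanishes at $x$. Thus $b(s)$ commutes with $v$, by (2).

We may therefore expand $(v+sb(s))^k$ with all factors $v$ on the left. Since $v$ vanishes along $f$,
$$\big(v_{\tilde f(-s)}^k\varphi\big)(f(t))=s^k\big(b(s)^k\varphi\big)(f(t)).$$
By (4), the left side is $Q_k(t\alpha+s\beta)$ plus terms of degree greater than $2k$ in $(s,t)$. Comparing coefficients of $s^k$ gives
$$(u_\beta^k\varphi)(f(t))=c_k(\varphi)\,t^k+O(t^{k+1}). \tag{5}$$

Now consider
$$\varphi\big(\exp(\lambda u_\beta)f(t)\big)=\sum_{k\ge0}\frac{\lambda^k}{k!}(u_\beta^k\varphi)(f(t)).$$
The coefficient of $t^j$ on the left is an entire function of $\lambda$. By (5), it is a polynomial of degree at most $j$, whose coefficient of $\lambda^j$ is $c_j(\varphi)/j!$. Hence, coefficient by coefficient,
$$\varphi\circ f_\lambda\ \longrightarrow\ \sum_{j\ge0}c_j(\varphi)\frac{t^j}{j!}\qquad(\lambda\to\infty).$$
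By the symmetry of $c_j$, the series $\varphi\circ\tilde f_\lambda$ has the same limit. Taking for $\varphi$ the coordinate functions, we see that $f_\lambda$ and $\tilde f_\lambda$ tend to the same formal arc, which has velocity $\gamma$.

Choose a coordinate $z_1$ with $dz_1(\gamma)\ne0$, and write the germs as graphs over $z_1$. The Taylor coefficients of such a graph depend continuously on those of a parametrization, and do not depend on which parametrization is used. So $R$ and $\tilde R$ have the same germ at the marked point. They are therefore the same irreducible curve with the same marked branch. This proves $R=\tilde R$.

**Step 4. The contradiction.**

By (R1), the two arcs in $K_x$ lift near $\varepsilon=0$ to holomorphic arcs $r_\varepsilon,\tilde r_\varepsilon$ in $H_x$. By (3) and Step 3, we can choose the lifts so that
$$r_0=\tilde r_0,\qquad r_\varepsilon'(0)=\gamma+\varepsilon\alpha,\qquad\tilde r_\varepsilon'(0)=\gamma+\varepsilon\beta.$$
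Let $\delta:H_x\to T_xX$ be the map $r\mapsto r'(0)$. The image $W$ of its differential at $r_0$ is a linear subspace containing $\alpha$ and $\beta$.

Step 2 gives $B(\delta,\delta)=0$ on $H_x$. Since $\gamma\in\ker B$, also $B(\delta-\gamma,\delta-\gamma)=0$. As $H_x$ is smooth at $r_0$, the quadratic term of this identity shows that $B(\xi,\xi)=0$ for all $\xi\in W$. Polarizing gives $\gamma=B(\alpha,\beta)=0$, a contradiction. ∎

## 4. Proof of Theorem 1

Let $\kappa$ be the Killing form of $\mathfrak g$ and $\mathfrak k$ its kernel. By Cartan's criterion, $\mathfrak k$ is solvable. Proposition 4 gives $\mathfrak k\cap\mathfrak g^2_x=0$ for general $x$.

If $v\in\mathfrak g_x^i$ and $w\in\mathfrak g_x^j$, then $\operatorname{ad}v\circ\operatorname{ad}w$ raises vanishing orders by at least $i+j-2$. It is therefore nilpotent when $i+j\ge3$. Hence
$$\kappa(\mathfrak g_x^3,\mathfrak g)=0,\qquad\kappa(\mathfrak g_x^2,\mathfrak g_x^1)=0.$$
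The first identity gives $\mathfrak g_x^3\subset\mathfrak k\cap\mathfrak g_x^2=0$. The second gives an injection $\mathfrak g_x^2\hookrightarrow(\mathfrak g/\mathfrak g_x^1)^*$, and $\mathfrak g/\mathfrak g^1_x$ embeds in $T_xX$. This proves part 1.

Since $\mathfrak g_x^1/\mathfrak g_x^2$ embeds in $\mathfrak{gl}(T_xX)$, we get $\dim\mathfrak g\le n+n^2+n$. If equality holds, the stabilizer of $x$ in $\operatorname{Aut}^0(X)$ maps onto $\operatorname{GL}(T_xX)$. It preserves $\mathcal C_x$, so $\mathcal C_x=\mathbb P(T_xX)$, and $X\cong\mathbb P^n$ by (R5). The converse is clear. This proves part 2.

For part 3 we argue as in [A, Lemma 5.1]. If $X$ is Fano, $\operatorname{Aut}(X)$ is a linear algebraic group. The subgroup of elements with the same $2$-jet at $x$ as the identity has Lie algebra $\mathfrak g^3_x=0$, so it is finite. A finite group can be linearized near a fixed point. This one acts trivially on $T_xX$, so it is trivial. ∎

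## 5. Proof of Theorem 2

Let $G=\operatorname{Spin}(2m+1)$, and let $\Delta$ be its spin representation, of dimension $2^m$. Consider the orthogonal Grassmannians
$$Y=\operatorname{OG}(m-1,2m+1),\qquad Z=\operatorname{OG}(m,2m+1),$$
of dimensions $(m-1)(m+4)/2$ and $m(m+1)/2$. Let $S\subset\Delta\otimes\mathcal O_Y$ be the rank two spinor bundle. Its fibre at $y$ consists of the spinors annihilated by the isotropic subspace $y$.

We use the following facts from [P, §§1.2 and 1.4]. The closure $X_m$ of the orbit of a sum of highest weight vectors in $\mathbb P(V(\omega_{m-1})\oplus V(\omega_m))$ is a Fano manifold of Picard number one. Its closed $G$-orbits are $Y$ and $Z$. The open set $X_m\setminus Z$ is the total space of the homogeneous bundle on $Y$ whose fibre is irreducible of highest weight $\omega_m-\omega_{m-1}$.

That bundle is $S^*$, since the weights of the fibre of $S$ are $\omega_m$ and $\omega_{m-1}-\omega_m$. In particular, $n=m(m+3)/2$, and $Z$ has codimension $m$.

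Each $\ell\in\Delta^*$ restricts to a section of $S^*$. This section is nonzero if $\ell\neq0$, because $\Delta$ is irreducible. Translation by it in the fibres defines a vector field $v_\ell$ on $X_m\setminus Z$, which extends to $X_m$ by Hartogs' theorem. Thus $\dim\mathfrak g\ge2^m$. At any point $x$ over $y\in Y$, the order of $v_\ell$ equals the order of $\ell|_S$ at $y$.

To estimate this order, write $\mathbb C^{2m+1}=A\oplus N\oplus A^*$. Here $A$ and $A^*=y$ are dual isotropic subspaces of dimension $m-1$, and $N$ is the three-dimensional orthogonal complement of their sum. Then
$$\Delta=\bigoplus_{j=0}^{m-1}\Delta_j,\qquad\Delta_j=\Lambda^jA\otimes\mathbb C^2,\qquad S_y=\Delta_0.$$
The subalgebra $\mathfrak n=(A\wedge N)\oplus\Lambda^2A$ is complementary to the stabilizer of $y$. So $\xi\mapsto\exp(\xi)y$, for $\xi\in\mathfrak n$, is a chart of $Y$. Over it, the sections $\exp(\xi)s$ with $s\in\Delta_0$ trivialize $S$.

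The two summands of $\mathfrak n$ raise the degree in $\Delta$ by one and two respectively. Suppose that $\ell$ annihilates $\Delta_j$ for all $j\le2k-2$. Then $\ell(\xi^is)=0$ for $i<k$, so $\ell(\exp(\xi)s)$ vanishes to order at least $k$ at $\xi=0$. Such $\ell$ form a space of dimension $2\sum_{j\ge2k-1}\binom{m-1}{j}$. This proves the stated inequality.

It follows that $\mathfrak g^k_x\neq0$ for $k=\lfloor m/2\rfloor$, so (HM1) fails for $m\ge6$. For example, $X_6$ has dimension $27$, with $\dim\mathfrak g^3_x\ge2$ and $\dim\mathfrak g_x^2\ge32$.

For $m=14$ we have $n=119$ and
$$2^{14}=16384>14400=(n+1)^2.$$
Passing from $m$ to $m+1$ multiplies $(n+1)^2$ by $(m+3)^2/(m+1)^2$, which is less than $2$ for $m\ge14$. So (HM2) fails for all $m\ge14$. ∎

## 6. Proof of Theorem 3

Identify the open orbit with $V=\mathbb C^n$, acting on itself by translations. Since $V$ is affine, its complement $D$ has pure codimension one. Since $\operatorname{Pic}V=0$ and $V$ has only constant units, the components of $D$ form a basis of $\operatorname{Pic}X$. Hence $D$ is irreducible and ample. Translation fields are tangent to $D$.

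Fix one minimal rational component. By translation, (R1)–(R3) hold at every point of $V$. The part of the universal family lying over $V$ is irreducible and isomorphic to $V\times K_0$. So $K_0$ is irreducible, as in [FH2, Proposition 2.2]. Put $p=\dim K_0$.

**Lemma 5.** *Every minimal curve $C$ has $D\cdot C=1$.*

*Proof.* Let $f$ parametrize a general minimal curve. It is standard, and it meets $D$ transversally at $d=D\cdot C\ge1$ points, all in the smooth locus of $D$. The bundle $f^*\Omega_X^1(\log D)$ has rank $n$ and degree $d-p-2$. By Riemann–Roch, it has at least $n+d-p-2$ independent sections.

Let $\omega$ be a section. Its pairings with the translation fields are regular functions on $\mathbb P^1$, hence constant. So over $V$ it equals the constant covector $d\ell$, for some $\ell\in V^*$.

The induced logarithmic form on $\mathbb P^1$ is the exact form $d(\ell\circ f)$, which has no residues. By transversality, $\omega$ is then a section of $f^*\Omega^1_X$. That bundle has exactly $n-1-p$ independent sections. Hence $d\le1$. ∎

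Thus every $f\in H_0$ meets $D$ exactly once, transversally, at a smooth point of $D$. Put
$$M=\{f\in H_0:f(\infty)\in D\}.$$
This is a principal $\mathbb C^*$-bundle over $K_0$, where $\mathbb C^*$ rescales the parameter $t$. Its tangent space $T_fM$ consists of the sections of $f^*T_X(-\log D)$ vanishing at $0$.

Each $f\in M$ restricts to a polynomial map $\mathbb C\to V$. The degrees are bounded by the pole orders of the linear coordinates along $D$. Let $e$ be the largest degree that occurs, and put
$$\mathcal P=\{f_1t+\dots+f_et^e:f_i\in V\}.$$
The map $M\to\mathcal P\setminus\{0\}$ is an injective immersion. It is proper, because $M/\mathbb C^*$ is compact and $\mathbb C^*$ acts on $\mathcal P$ with positive weights. We therefore regard $M$ as a closed submanifold of $\mathcal P\setminus\{0\}$, and $T_fM$ as a subspace of $\mathcal P$.

**Lemma 6.** *The VMRT $\mathcal C_0$ spans $\mathbb P(V)$.*

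*Proof.* Suppose that $\ell\in V^*$ is nonzero and $\ell(f_1)=0$ for all $f\in M$. The polynomial $f(t+s)-f(s)$ also lies in $M$, so $\ell(f'(s))=0$ for all $s$. Thus $\ell$ is constant on every minimal curve that meets $V$.

Let $D_0$ be the closure in $X$ of $\{\ell=0\}$. A general minimal curve misses $D_0\cap V$, and it misses $D_0\cap D$ by (R4). This contradicts the ampleness of $D_0$. ∎

**Lemma 7.** *If $X\not\cong\mathbb P^n$, then $e=1$.*

*Proof.* Suppose that $e\ge2$. If $j=\sum j_it^i$ lies in $T_fM$, then $j/t$ and the constant $j_1$ are both sections of $f^*T_X(-\log D)$. Hence $j/t-j_1\in T_fM$. Applying this $e-1$ times gives
$$j\in T_fM\ \Longrightarrow\ j_et\in T_fM. \tag{6}$$
Taking $j=tf'(t)$ shows that the linear vector field $f\mapsto f_et$ on $\mathcal P$ is tangent to $M$. Since $e\ge2$, its flow is $\Phi_s(f)=f+sf_et$. This flow preserves $M$, and (6) gives
$$T_{\Phi_s(f)}M=\Phi_s(T_fM)=T_fM. \tag{7}$$

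Fix a standard $f\in M$ with $\sigma:=f_e\neq0$. A section of $f^*T_X$ vanishing twice at $0$ is a multiple of $t^2f'(t)$, whose value at $\infty$ is transverse to $D$. So $j\mapsto j_1$ is injective on $T_fM$. Its image $P\subset V$ has dimension $p+1$ and contains $f_1$ and $\sigma$.

For $\varepsilon\neq0$, put
$$f^\varepsilon(t)=\Phi_{1/\varepsilon}(f)(\varepsilon t)=f(\varepsilon t)+\sigma t.$$
These polynomials lie in $M$, and so does their nonzero limit $f^0=\sigma t$. By (7),
$$T_{f^\varepsilon}M=\{j(\varepsilon t)/\varepsilon:j\in T_fM\}.$$
Letting $\varepsilon\to0$ and using the smoothness of $M$, we obtain $T_{f^0}M=Pt$.

The classes $[\Phi_s(f)]$, together with $[f^0]$ at $s=\infty$, define a morphism $\psi:\mathbb P^1\to K_0$ with $\tau\psi(s)=[f_1+s\sigma]$. By (R2), $f_1+s\sigma$ is never zero. So $\tau\psi$ is an isomorphism onto a line in $\mathbb P(P)$.

At each $\Phi_s(f)$, and at $f^0$, we have shown that $j\mapsto j_1$ maps the tangent space of $M$ isomorphically onto $P$. Therefore $d\tau$ identifies $\psi^*T_{K_0}$ with the restriction of $T_{\mathbb P(P)}$ to that line. This bundle is ample.

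Hence $\psi$ is very free, and its deformations join two general points of $K_0$ [Ko, II.3.10]. They have degree one with respect to $\tau^*\mathcal O(1)$, so their images under $\tau$ are lines. Thus the irreducible variety $\mathcal C_0$ contains the line through two general points of itself, and so it is a linear space. By Lemma 6 and (R5), $X\cong\mathbb P^n$. ∎

**Euler symmetry.** Projective space is Euler-symmetric, so assume $X\not\cong\mathbb P^n$. By Lemma 7, every minimal curve meeting $V$ has a parametrization $f(t)=c+t\alpha$. Along it, the Euler field $E=\sum z_i\partial_{z_i}$ equals $c+tf'(t)$, which is a regular section of $f^*T_X$.

If $E$ had a pole along $D$, its leading coefficient would be nonzero outside a subset of codimension at least two in $X$. By (R4), $E$ would then have a pole along a general minimal curve. Hence $E\in\mathfrak g$.

The flow of $E$ extends scalar multiplication on $V$ to $X$. Scalar multiplications and translations act algebraically and linearly on $H^0(X,kD)\subset\mathbb C[V]$. Choose $k$ with $kD$ very ample. In the resulting embedding, the dilations centred at any point of $V$ give the required $\mathbb C^*$-action.

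**Uniqueness.** Let $\mathfrak a,\mathfrak a'\subset\mathfrak g$ be the Lie algebras of two additive actions on $X\not\cong\mathbb P^n$. By Lemma 6 and Theorem 1, there is a point $x$ in both open orbits with $\mathfrak g_x^3=0$.

Let $E,E'\in\mathfrak g$ be the two Euler fields centred at $x$. The $(-1)$-eigenspaces of $\operatorname{ad}E$ and $\operatorname{ad}E'$ consist of the constant fields in the respective linear coordinates. They are therefore $\mathfrak a$ and $\mathfrak a'$.

Both Euler fields have the identity as linear part at $x$, so $w=E'-E$ lies in $\mathfrak g^2_x$. Then $[E,w]-w\in\mathfrak g_x^3=0$. It follows that
$$\exp(-\operatorname{ad}w)E=E+w=E'.$$
So an element of $\operatorname{Aut}^0(X)$ conjugates $\mathfrak a$ to $\mathfrak a'$, and hence conjugates the two connected subgroups. ∎
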